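\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\bias}{\operatorname{bias}}
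\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}
\title{Low-Error Extractors for Small-Space Sources\\ with Polylogarithmic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A space $s$ source is a distribution over $n$ bits that is produced by an algorithm with $s$ bits of memory. Chattopadhyay and Goodman (FOCS'21) gave extractors for such sources with polynomially small error for entropy $k\geq s\cdot\polylog(n)$, and with negligible error for $k\geq n^{1/2+\delta}s^{1/2-\delta}$. They asked whether this gap can be closed. The first bound has since been improved, but to our knowledge all explicit extractors with negligible error still need $k\geq\sqrt n$. We prove two results.
\begin{enumerate}
\item For every error $\eps$, we extract $m$ bits in time $\poly(n)$ from space $s$ sources with entropy $k\geq 4s+3m+\polylog(n/\eps)$. Entropy about $2s$ is necessary even for constant error.
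\item We extract with error $\eps$ from the concatenation of three independent sources of \emph{unknown lengths}, each with entropy $\polylog(n/\eps)$.
\end{enumerate}
The first result follows from the second by a known reduction. The key ingredient in the second is a \emph{masking} technique. We add a mask to the input of the resilient function inside a two-source condenser. If the mask is constant, the condenser works as before. If the mask is pseudorandom, Braverman's theorem shows that the condenser cannot bias the rest of the extractor.
\end{abstract}

\section{Introduction}

Physical sources of randomness are biased and correlated, while algorithms and cryptographic protocols are designed for uniform bits. Extractors convert the former into the latter. The randomness in a source $\X$ is measured by its min-entropy $H_\infty(\X)=\min_x\log(1/\Pr[\X=x])$.

\begin{definition}[Extractor]
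A function $\Ext:\zo^n\to\zo^m$ is an \emph{extractor} with error $\eps$ for a family of sources if $\Ext(\X)$ is within statistical distance $\eps$ of uniform for each $\X$ in the family. It is \emph{explicit} if it can be computed in time $\poly(n)$.
\end{definition}

\paragraph{Samplable sources}
No function extracts from all sources of high min-entropy, so some structure must be assumed. Trevisan and Vadhan \cite{TV00} proposed bounding the resources of the process that samples the source. Kamp, Rao, Vadhan and Zuckerman \cite{KRVZ11} studied the case where that resource is memory.

\begin{definition}[Small-space source]
Consider a directed graph with layers $0,\dots,n$, each with at most $2^s$ vertices. Each edge goes from one layer to the next, and carries a bit and a transition probability. The $n$ bits read by a random walk from a fixed vertex in layer $0$ form a \emph{space $s$ source}.
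\end{definition}

Non-explicitly, entropy $O(s+\log(n/\eps))$ suffices for these sources, and entropy about $2s$ is necessary \cite{KRVZ11}. Explicit constructions fall into two regimes.

\paragraph{Polynomially small error}
Improving on Chattopadhyay and Li \cite{CL16}, Chattopadhyay and Goodman \cite{CG21} achieved error $n^{-\Omega(1)}$ for entropy $k\geq s\cdot\polylog(n)$. Chattopadhyay and Liao \cite{CL22} lowered this to $2s+\polylog(n)$, and Li \cite{Li23} reached $2s+O(\log n)$ for constant error. None of these constructions has negligible error.

\paragraph{Negligible error}
Cryptographic applications need error $n^{-\omega(1)}$, and here much less is known. Chattopadhyay and Goodman \cite{CG21} achieved error $2^{-n^{\Omega(1)}}$ for $k\geq Cn^{1/2+\delta}s^{1/2-\delta}$, by a reduction to adversarial sources. They later built much better extractors for adversarial sources \cite{CG25}, but the reduction itself fails below entropy $\sqrt n$. Li's recent sumset extractor \cite{Li26}, combined with the reduction of \cite{CL22}, has error $2^{-\Omega(n)}$ but needs $k\geq2s+\delta n$. Problem~1 of \cite{CG21} asks to bring the entropy requirement for low error closer to the one for polynomial error.

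\subsection{Summary of our results}

\subsubsection{Small-space extractors with low error and low entropy}

Our main theorem solves this problem.

\begin{THM}\label{thm:main}
There is a universal constant $C$ such that for all $n,k,s,m\in\mathbb N$ and $\eps\in(0,1/2)$ with
\[
k\geq 4s+3m+\log^C(n/\eps),
\]
there is an explicit extractor $\Ext:\zo^n\to\zo^m$ with error $\eps$ for space $s$ sources with min-entropy $k$.
\end{THM}

The running time is a fixed polynomial in $n$, whatever the value of $\eps$. In particular, once $k\geq4s+\polylog(n)$, we extract $\Omega(k-4s)$ bits with error $2^{-(k-4s)^{\Omega(1)}}$. This improves both main extractors of \cite{CG21}. For $s=\polylog(n)$, it lowers the entropy needed for negligible error from about $\sqrt n$ to $\polylog(n)$. Our coefficient of $s$ is $4$, so for $k$ between $2s$ and $4s$ the results of \cite{CL22,Li23,Li26} remain the best available.

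\subsubsection{Extractors for three sources of unknown lengths}

Following \cite{CG21}, an \emph{$(n,r,k)$-independent source sequence} is a concatenation of $r$ independent sources of total length $n$, each with min-entropy at least $k$. The extractor is not told the individual lengths. Theorem~\ref{thm:main} is a consequence of the following result.

\begin{THM}\label{thm:seq}
There is a universal constant $C$ such that whenever $\eps\in(0,1/2)$ and $k\geq m+\log^C(n/\eps)$, there is an explicit extractor $\Ext:\zo^n\to\zo^m$ with error $\eps$ for $(n,3,k)$-independent source sequences.
\end{THM}

For known lengths, low-error three-source extractors are due to Li \cite{Li15}. Replacing three by two in Theorem~\ref{thm:seq} would give low-error two-source extractors for polylogarithmic entropy, which is a major open problem. The lowest entropy we know of for that problem is $n^{1-\Omega(1)}$, in unpublished work of Doron and Goodman reported in \cite{Li26}. We have not seen that work and cannot compare techniques.

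\section{Overview of Techniques}

The route suggested in \cite{CG21} is to construct low-error affine extractors for low entropy. We avoid this by using the fact that our three sources, which we call \emph{parties}, occupy intervals.

\paragraph{Finding a seed}
Place a complete binary tree over the $n$ coordinates. At each node, apply a low-error two-source condenser to the two halves of its interval. Let $S_j$ be the XOR of the results at height $j$. Consider the lowest node that contains entropy from two parties, say parties 1 and 2. Its halves are independent sources, and it contains no entropy from party 3. So one of the $\log n$ strings $S_j$ is a good seed for party 3. Correlation breakers are the standard tool for combining a few candidate seeds.

\paragraph{The obstacle}
A higher node may have the entire source inside one of its halves. The condenser then has no guarantee. Its output is a complicated function of all three parties, and it may be correlated with the bits we hope to output. We cannot discard these nodes, since for another source they produce the good seed.

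\paragraph{Masking}
Following \cite{CZ19,BCDT19}, our condenser has the form $F(R(x,y))$. Here $R$ is a table of $\poly(n)$ bits, each computable with little communication, and $F$ is a constant-depth circuit. We replace it with
\[
F(R(x,y)\oplus\mu),
\]
where the mask $\mu$ is extracted from the node's own input, using the seeds from lower heights.

At the lowest node that sees two parties, we can fix $\mu$ at a small cost in entropy, and a constant mask does no harm. At a node that sees all three parties, a good seed is already available. So any few bits of $\mu$, together with an output bit of the extractor, look uniform to short communication protocols. It follows that the \emph{whole} table $R\oplus\mu$, together with that output bit, is almost $t$-wise independent, however $R$ is distributed. By Braverman's theorem \cite{Bra10}, the value of $F$ then has negligible correlation with the output bit.

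This use of masks is the new idea of the paper. In \cite{CZ19}, Braverman's theorem is applied only to the good entries of the table, and the influence of the bad entries causes polynomial error. After masking there are no bad entries. Our other components adapt known constructions, and we credit them where they appear.

\paragraph{Organization}
Section~\ref{sec:prelim} states the results we import. Section~\ref{sec:tools} builds the condenser and proves the masking lemma. Section~\ref{sec:seq} proves Theorem~\ref{thm:seq}, and Section~\ref{sec:space} deduces Theorem~\ref{thm:main}. Section~\ref{sec:future} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation}
Logarithms are base $2$, linearity is over $\mathbb F_2$, and $\circ$ denotes concatenation. We write $\U_m$ for a uniform $m$-bit string. Circuits have AND and OR gates of unbounded fan-in, negations are free, and size counts both gates and inputs. A \emph{parity decision tree} of depth $q$ adaptively queries at most $q$ linear forms of its input.

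\paragraph{Discrete probability}
For a random bit $\Z$, let $\bias(\Z)=|\E(-1)^{\Z}|$. By the XOR lemma, if every nonempty XOR of $b$ random bits has bias at most $\delta$, then the bits are $2^{b/2}\delta$-close to uniform.

For independent $\A,\B$, a \emph{rectangle} is an event $\{\A\in\mathcal A,\ \B\in\mathcal B\}$. A deterministic protocol with $c$ bits of communication partitions the inputs into at most $2^c$ rectangles. For any number of parties with independent inputs, conditioning on the transcript of a protocol preserves independence.

\begin{fact}\label{fact:fix}
Conditioning on an event of probability $p$ lowers the min-entropy of any random variable by at most $\log(1/p)$. Hence, except with probability $\eta$, fixing a $T$-bit random variable lowers all min-entropies simultaneously by at most $T+\log(1/\eta)$.
\end{fact}

\paragraph{Extractors and condensers}
A function $L:\zo^n\times\zo^d\to\zo^m$ is a \emph{seeded extractor} for entropy $k$ with error $\eps$ if $L(\X,\U_d)$ is $\eps$-close to uniform whenever $H_\infty(\X)\geq k$. It is \emph{strong} if the distance of $L(\X,\sigma)$ from uniform is at most $\eps$ on average over the seed $\sigma$. It is \emph{linear} if each map $L(\cdot,\sigma)$ is linear.

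\begin{theorem}[\cite{Tre01,RRV02}]\label{thm:lext}
For all $n,\eps$ there is $d=O(\log^3(n/\eps))$ such that for every $m\leq n$ there is an explicit linear strong extractor $L:\zo^n\times\zo^d\to\zo^m$ for entropy $m+O(d)$ with error $\eps$.
\end{theorem}

\begin{theorem}[\cite{GUV09}; for linearity see \cite{CI17}]\label{thm:guv}
For all $k\leq n$ and $\eps>0$, the following explicit functions exist, with $n$-bit input and seed length $d=O(\log(n/\eps))$.
\begin{enumerate}
\item A linear seeded function with $O(k+d)$ output bits, whose output on a source of min-entropy $k$ and a uniform seed is $\eps$-close to having min-entropy $k$.
\item A seeded extractor for entropy $k$ with error $\eps$ and $\lfloor k/2\rfloor$ output bits.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{CGL16}]\label{thm:nm}
There is a constant $\gamma\in(0,1)$ such that for all large $\ell$ there is an explicit $\nmExt:\zo^\ell\times\zo^\ell\to\zo$ with the following property. Let $\X,\Y$ be independent with min-entropy at least $\ell-\ell^\gamma$. Let $(f_i,g_i)$ be at most $\ell^\gamma$ pairs of functions from $\zo^\ell$ to itself, where no $f_i$ has a fixed point. Then $\nmExt(\X,\Y)\circ(\nmExt(f_i(\X),g_i(\Y)))_i$ is $2^{-\ell^\gamma}$-close to $\U_1\circ(\nmExt(f_i(\X),g_i(\Y)))_i$.
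\end{theorem}

The conclusion extends to random variables $\X_i,\Y_i$ in place of $f_i(\X),g_i(\Y)$, provided that $(\X,\X_1,\dots)$ is independent of $(\Y,\Y_1,\dots)$ and that $\X_i\neq\X$ always. To see this, write each tuple as a function of its first entry and some independent randomness, and fix that randomness.

\paragraph{Constant-depth circuits}
We use the resilient function of Chattopadhyay and Zuckerman.

\begin{theorem}[\cite{CZ19}]\label{thm:res}
For every constant $\delta>0$ and all large $N$, there is an explicit monotone $f:\zo^N\to\zo$, computed by a circuit of depth $4$ and size $N^{O(1)}$, with $|\E f(\U_N)-1/2|\leq N^{-\Omega(1)}$. Moreover, for every $Q\subseteq[N]$, a uniform assignment to the variables outside $Q$ leaves $f$ undetermined with probability at most $|Q|/N^{1-\delta}$.
\end{theorem}

Call a random string \emph{$t$-balanced} if every nonempty XOR of at most $t$ of its bits has bias at most $2^{-t}$.

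\begin{theorem}[\cite{Bra10,AGM03}]\label{thm:brav}
There is an integer constant $C_1\geq1$ such that for every integer $\lambda\geq2$, no circuit of depth $6$ and size $2^\lambda$ distinguishes a $\lambda^{C_1}$-balanced string from uniform with advantage greater than $2^{-\lambda}$.
\end{theorem}

Indeed, by \cite{Bra10}, $t_0$-wise independence fools these circuits with error $2^{-\lambda-1}$ for some $t_0=\lambda^{O(1)}$. By \cite{AGM03}, for $t\geq t_0$, a $t$-balanced string of length at most $2^\lambda$ is $2^{\lambda t_0-t}$-close to a $t_0$-wise independent one.

\section{Maskable condensers via correlation breakers and resilient functions}\label{sec:tools}

In this section we construct the condenser, and analyze it first with a constant mask and then with a pseudorandom mask. Throughout, $n$ is a sufficiently large power of two.

\subsection{A correlation breaker that makes few linear queries}

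We need a variant of the affine correlation breakers of \cite{Li16,CL16,CL22}. It must allow each call to have its own source, and it must read that source through a short linear map. The proof is a standard alternating extraction argument.

\begin{lemma}\label{lem:cb}
There is an integer constant $C_0\geq1$ such that for every integer $w\geq\log n$ with $D:=w^{C_0}\leq n$, there is an explicit $\CB:\zo^n\times\zo^D\times\zo^w\to\zo$ with the following properties.
\begin{enumerate}
\item For each $y$ there is a linear map $M_y$ with at most $D$ output bits such that $\CB(x,y,a)$ is determined by $(M_yx,y,a)$.
\item Let $0\leq r\leq w$, and let $(\A_0,\dots,\A_r)$ be independent of $(\B_0,\dots,\B_r,\Y_0,\dots,\Y_r)$. Suppose that $H_\infty(\A_0)\geq D$ and $H_\infty(\Y_0)\geq D-w$, and that the \emph{advice} strings $a_1,\dots,a_r$ all differ from $a_0$. Then
\[
\bias\Big(\bigoplus_{i=0}^r\CB(\A_i\oplus\B_i,\Y_i,a_i)\Big)\leq2^{-w}.
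\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=O(w^3)$ be the seed length in Theorem~\ref{thm:lext} for error $2^{-3w}$. Choose $\ell=w^{O(1)}$ with $\ell^\gamma\geq(w+1)e+3w$, and let $L$ be the extractor from that theorem with $\ell$ output bits. Choose $C_0$ so that $D-(w+1)(e+\ell)-3w$ exceeds the entropy requirement of $L$. Take $\nmExt$ with input length $\ell+w$. Padding $y$ with zeros to length $n$, define
\[
z=L(x,y_{\leq e}),\qquad y'=L(y,z_{\leq e}),\qquad \CB(x,y,a)=\nmExt(z\circ a,\ y'\circ a),
\]
where the subscript $\leq e$ denotes the first $e$ bits. Property 1 holds with $M_y=L(\cdot,y_{\leq e})$.

For Property 2, let $\Z_i,\Y'_i$ be the values of $z,y'$ in call $i$. First fix $(\Y_i)_{\leq e}$ and $L(\B_i,(\Y_i)_{\leq e})$ for all $i$. These are at most $(w+1)(e+\ell)$ bits, and they are independent of the $\A_i$. Each $\Z_i$ is now a function of $\A_i$, so the tuples $(\Z_i)_i$ and $(\Y_i)_i$ are independent. By Fact~\ref{fact:fix}, except with probability $2^{-2w}$, the source $\Y_0$ still meets the entropy requirement of $L$.

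The seed $(\Y_0)_{\leq e}$ had min-entropy at least $e-w$. So the distance of $\Z_0$ from uniform is at most $2^w\cdot2^{-3w}$ on average over the fixing. At this cost, we modify the tuple $(\Z_i)_i$ so that $\Z_0$ is exactly uniform.

Next fix $(\Z_i)_{\leq e}$ for all $i$. Each $\Y'_i$ is now a function of $\Y_i$, so $(\Z_i)_i$ and $(\Y'_i)_i$ are independent. On average $\Y'_0$ is $2^{-3w}$-close to uniform, and at this cost we treat it as uniform. Except with probability $2^{-2w}$, we have $H_\infty(\Z_0)\geq\ell-(w+1)e-2w$.

Both inputs of call $0$ to $\nmExt$ now lack at most $\ell^\gamma$ bits of min-entropy, and $\Z_i\circ a_i\neq\Z_0\circ a_0$ for $i\geq1$. So Theorem~\ref{thm:nm} applies, with error at most $2^{-3w}$. In total the XOR is $5\cdot2^{-2w}$-close to uniform, and its bias is at most $2^{-w}$.
\end{proof}

\subsection{Condensing with a constant mask}

The next lemma is a version of the low-error condenser of Ben-Aroya, Cohen, Doron and Ta-Shma \cite{BCDT19}. Its table is generated as in \cite{Li15,CZ19,BDT17}. We include a proof because we need the two structural properties and the mask.

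\begin{lemma}\label{lem:cond}
There are constants $C_2,\beta>0$ such that the following holds for $N=n^{C_2}$ and every integer $d$ with $\log n\leq d\leq n^\beta$. There are an integer $q=d^{O(1)}$ and explicit functions
\[
R:\zo^n\times\zo^n\to\zo^{N\times d},\qquad F:\zo^{N\times d}\to\zo^d
\]
with the following properties.
\begin{enumerate}
\item Each entry of $R$ is computed by a parity decision tree of depth $q$.
\item Each bit of $F$ is computed by a circuit of depth $4$ and size $n^{O(1)}$.
\item For every fixed $\mu\in\zo^{N\times d}$ and all independent $\X,\Y$ with min-entropy at least $q$,
\[
H_\infty\big(F(R(\X,\Y)\oplus\mu)\big)\geq d-2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a sampler. For $\log n\leq D\leq\sqrt n$, compose the two functions of Theorem~\ref{thm:guv}, each for entropy $2D$ and error $n^{-2}/2$. This gives a seeded extractor $\Samp:\zo^n\times[N]\to\zo^D$ with error $n^{-2}$. After padding the seed, $N=n^{C_2}$ for a constant $C_2$ that does not depend on $D$. Each $\Samp(\cdot,\alpha)$ is determined by $O(D)$ linear forms of its input. Furthermore:
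\begin{quote}
$(*)$ If $T\subseteq\zo^D$ has density at most $n^{-2}$, then fewer than $2^{2D}$ strings $y$ satisfy $\Samp(y,\alpha)\in T$ for more than $2N/n^2$ indices $\alpha$.
\end{quote}
Otherwise the extractor would fail on the uniform distribution over these strings.

Let $f$ be given by Theorem~\ref{thm:res} with $\delta=1/(2C_2)$, and let $F$ apply $f$ to each of the $d$ columns. Let $\lambda$ be a large constant multiple of $d$, and put $t=\lambda^{C_1}$. Choose $w=O(t\log n)$ with $4(Nd)^t2^{-w}\leq n^{-2}$, and take $\CB$ and $D$ from Lemma~\ref{lem:cb}. If $\beta$ is small enough, then $D\leq\sqrt n$. Define
\[
R(x,y)_{\alpha,c}=\CB\big(x,\Samp(y,\alpha),(\alpha,c)\big).
\]
An entry is computed by querying $O(D)$ linear forms of $y$, and then at most $D$ linear forms of $x$. So Properties 1 and 2 hold for some $q=O(D)$, and we take $q\geq2D+d$.

For Property 3, call $u_0\in\zo^D$ \emph{bad} if for some $0\leq r<t$, some distinct $a_0,\dots,a_r\in[N]\times[d]$ and some $u_1,\dots,u_r$,
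\[
\Big|\E(-1)^{\bigoplus_{i=0}^r\CB(\X,u_i,a_i)}\Big|>2^{-w}.
\]
Fix $(a_0,\dots,a_r)$ and the sign of the expectation. The strings that are bad for this choice have density less than $2^{-w}$. If not, let $\Y_0$ be uniform over them and let $\Y_1,\dots,\Y_r$ be its witnesses. This contradicts Lemma~\ref{lem:cb} with $\A_i=\X$ and $\B_i=0$. By a union bound, the bad strings have density at most $4(Nd)^t2^{-w}\leq n^{-2}$.

By $(*)$, except with probability $2^{2D-q}\leq2^{-d}$ over $y\sim\Y$, the set $Q$ of rows $\alpha$ with $\Samp(y,\alpha)$ bad has size at most $2N/n^2$. Fix such a $y$. The entries of $R(\X,y)\oplus\mu$ in the rows outside $Q$ form a $t$-balanced string.

Let $z\in\zo^d$. Consider the circuit that reads these entries, fills every row in $Q$ with $z$, and accepts if $F$ then outputs $z$. Since $f$ is monotone, it accepts whenever $F(R(\X,y)\oplus\mu)=z$. On uniform input it accepts with probability at most
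\[
\big(1/2+N^{-\Omega(1)}+2n^{-3/2}\big)^d\leq2\cdot2^{-d},
\]
provided $\beta$ is small enough. It has depth $5$ and size at most $2^\lambda$. So by Theorem~\ref{thm:brav}, it accepts the actual entries with probability at most $3\cdot2^{-d}$. Adding the probability of an exceptional $y$ gives $\Pr[F(R(\X,\Y)\oplus\mu)=z]\leq4\cdot2^{-d}$.
\end{proof}

\subsection{The masking lemma}

We now turn to pseudorandom masks. The following lemma assumes nothing about the distribution of the table $\rho$.

\begin{lemma}[Masking lemma]\label{lem:mask}
Let $\lambda\geq2$ be an integer and $t=\lambda^{C_1}$. Let $\A,\B$ be independent, let $\cR$ be a rectangle, and let $\rho_1,\dots,\rho_M,\mu_1,\dots,\mu_M,\xi$ be Boolean functions of $(\A,\B)$. Suppose that:
\begin{enumerate}
\item each $\rho_i$ is computed by a deterministic protocol with $c$ bits of communication;
\item for every nonempty XOR $g$ of at most $t$ of $\mu_1,\dots,\mu_M,\xi$, and every rectangle $\cR'\subseteq\cR$, we have $|\E[\one_{\cR'}(-1)^g]|\leq2^{-t(c+2)}$.
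\end{enumerate}
Then every circuit $K:\zo^M\to\zo$ of depth $5$ and size $2^{\lambda-1}$ satisfies
\[
\big|\E\big[\one_{\cR}\cdot K(\rho\oplus\mu)\cdot(-1)^\xi\big]\big|\leq2^{1-\lambda}.
\]
\end{lemma}

\begin{proof}
We may assume $\Pr[\cR]\geq2^{-t}$, since otherwise the bound is trivial. We claim that conditioned on $\cR$, the string $(\rho\oplus\mu)\circ\xi$ is $t$-balanced.

A nonempty XOR of at most $t$ of its bits equals $g\oplus g'$, where $g$ is as in the second hypothesis and $g'$ is an XOR of at most $t$ of the $\rho_i$. The protocols for these $\rho_i$ partition $\cR$ into at most $2^{tc}$ rectangles, on each of which $g'$ is constant. So the conditional bias is at most $2^t\cdot2^{tc}\cdot2^{-t(c+2)}=2^{-t}$, as claimed.

The circuits $K\wedge\xi$ and $K\wedge\neg\xi$ accept a uniform string with equal probability. By Theorem~\ref{thm:brav}, their acceptance probabilities conditioned on $\cR$ differ by at most $2^{1-\lambda}$.
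\end{proof}

\section{Extractors for independent source sequences via masking}\label{sec:seq}

The main result of this section is a version of Theorem~\ref{thm:seq} with short output. We lengthen the output in Section~\ref{sec:long}.

\begin{theorem}\label{thm:core}
There is a constant $C_3$ such that for all integers $n$ and $b\geq\log n$, there is an explicit extractor $\Ext:\zo^n\to\zo^b$ with error $2^{-b}$ for $(n,3,b^{C_3})$-independent source sequences.
\end{theorem}

\subsection{The construction}

By appending zeros, assume $n=2^h$, so that $h\leq b$. The theorem is vacuous unless $n\geq3$ and $b^{C_3}\leq n$. Thus, by taking $C_3$ large, we may assume that $n$ is large and that any fixed polynomial in $b$ is below any fixed positive power of $n$.

\paragraph{Parameters}
We choose the following, in order.
\begin{itemize}
\item Let $\eta=2^{-3b}$. Let $d=O(b^3)$ be the seed length in Theorem~\ref{thm:lext} for error $\eta$, padded so that $d\geq3b$.
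\item Let $N,q,R,F$ be given by Lemma~\ref{lem:cond} for this $d$.
\item Let $\lambda=4hd$, $t=\lambda^{C_1}$ and $w=4htq$. Let $\CB$ and $D=w^{C_0}$ be given by Lemma~\ref{lem:cb}.
\item Let $L:\zo^n\times\zo^d\to\zo^D$ be the extractor of Theorem~\ref{thm:lext} with error $\eta$. It works for entropy $2D$.
\end{itemize}
All of $d,q,\lambda,t,w,D$ are $b^{O(1)}$, with exponents that do not depend on $C_3$. The choices are not circular, because the seed length of $L$ does not depend on its output length. Note that $\CB$ is a separate instance of Lemma~\ref{lem:cb} from the one inside $R$, with a much larger parameter $w$.

\paragraph{The tree}
The \emph{nodes} at height $j\in\{0,\dots,h\}$ are the $n/2^j$ consecutive intervals of length $2^j$ that partition $[n]$. The children $v0,v1$ of a node $v$ are its two halves. Let $x_v\in\zo^n$ be the string that agrees with $x$ on $v$ and is zero elsewhere.

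A \emph{label} is either an index in $[b]$, or a triple $(v,\alpha,c)$ with $v$ a node and $(\alpha,c)\in[N]\times[d]$. For a label $\tau$ and seeds $\sigma_1,\dots,\sigma_j\in\zo^d$, define
\[
G_\tau(x;\sigma_1,\dots,\sigma_j)=\bigoplus_{i=1}^j\CB\big(x,L(x,\sigma_i),(\tau,i)\big).
\]
Here the pairs $(\tau,i)$ are encoded as distinct $w$-bit strings, and an empty XOR is $0$. For a node $v$ at height $j\geq1$ and seeds $\sigma_{<j}=(\sigma_1,\dots,\sigma_{j-1})$, define its \emph{mask} and its \emph{output} by
\begin{align*}
\mu_v(x;\sigma_{<j})_{\alpha,c}&=G_{(v,\alpha,c)}(x_v;\sigma_{<j}),\\
O_v(x;\sigma_{<j})&=F\big(R(x_{v0},x_{v1})\oplus\mu_v(x;\sigma_{<j})\big).
\end{align*}
For fixed seeds, $O_v$ depends only on $x_v$.

\paragraph{The extractor}
On input $x$, compute for $j=1,\dots,h$ the seed
\[
S_j=\bigoplus_{v\text{ at height }j}O_v(x;S_{<j}),
\]
and output
\[
\Ext(x)=\big(G_\tau(x;S_1,\dots,S_h)\big)_{\tau\in[b]}.
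\]
There are fewer than $n$ tables, each with $Nd$ entries, so this takes time $\poly(n)$.

\subsection{Proof of Theorem~\ref{thm:core}}

We will track how entropy is spread over the tree, in the spirit of \cite{BRSW12}. The following lemma removes intermediate amounts of entropy. It is a simple form of the density-restoring partitions of \cite{GPW17}.

\begin{lemma}\label{lem:part}
Let $\Z$ be a source, let $g_1,\dots,g_M$ be functions, and let $\kappa,\eta>0$. Apart from a set of probability at most $\eta$, the support of $\Z$ can be partitioned into cells of probability at least $\eta2^{-M\kappa}$ such that, conditioned on any cell, each $g_i(\Z)$ is constant or has min-entropy at least $\kappa$.
\end{lemma}

\begin{proof}
Suppose the set $T$ of unassigned points has probability greater than $\eta$. While some $g_i$ is nonconstant on $T$ and takes a value with conditional probability greater than $2^{-\kappa}$, restrict $T$ to the points with that value. Each $g_i$ is used at most once, so the final set is a valid cell. Remove it and repeat.
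\end{proof}

Let $\X$ be an $(n,3,b^{C_3})$-independent source sequence. Write $\X=\X^1\oplus\X^2\oplus\X^3$, where the \emph{parties} $\X^i$ are independent and vanish outside consecutive intervals $I_1,I_2,I_3$, respectively. Fix a nonempty $J\subseteq[b]$. We will show that
\begin{equation}\label{eq:goal}
\bias\Big(\bigoplus_{\tau\in J}\Ext(\X)_\tau\Big)\leq(8h+6)\eta.
\end{equation}
The right side is at most $2^{-3b/2}$, so the theorem then follows from the XOR lemma.

\paragraph{Step 1: Locating the entropy}
At each height, at most two nodes meet more than one of $I_1,I_2,I_3$. Let $\cV$ consist of these nodes and their children, so that $|\cV|\leq6h$. Put $\kappa=10h^2D$, and take $C_3$ large enough that $b^{C_3}>6h\kappa+3b$.

Apply Lemma~\ref{lem:part} to each party, with the functions $x\mapsto x_v$ for $v\in\cV$. At a cost of $3\eta$ in \eqref{eq:goal}, we condition each party on one of its cells. The parties remain independent, and by Fact~\ref{fact:fix} none of them is constant.

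Say that a node $v$ \emph{sees} party $i$ if $\X^i_v$ is now nonconstant. We keep this meaning of the word under all later conditioning. If $v\in\cV$ sees party $i$, then $H_\infty(\X^i_v)\geq\kappa$.

A leaf sees at most one party, and the root sees all three. Let $v^*$ be a node of least height that sees at least two parties, and let $j^*\geq1$ be its height. Every node below height $j^*$ sees at most one party, so every node at height $j^*$ sees at most two.

Let $\cW\subseteq\cV$ be the set of nodes that see both party 1 and party 3. Such a node contains $I_2$, so it also sees party 2. Therefore $\cW$ contains the root, it has at most one node at each height, and \emph{all its nodes are higher than $j^*$}.

It follows that $v^*$ sees parties 1 and 2, or parties 2 and 3. The rest of the proof does not distinguish left from right, so assume the former. One child of $v^*$ sees only party 1, the other sees only party 2, and both lie in $\cV$. Since $v^*$ contains the boundary between $I_1$ and $I_2$, any other node at height $j^*$ that sees party 1 sees no other party.

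\paragraph{Step 2: Fixing the lower seeds and one mask}
We condition on the transcript of the following protocol.
\begin{enumerate}
\item For $j=1,\dots,j^*-1$ in turn, each party announces the XOR of $O_v(\X;S_{<j})$ over the nodes at height $j$ that see it. These messages determine $S_j$, since nodes that see no party contribute constants.
\item Party 1 announces the XOR of $O_v(\X;S_{<j^*})$ over the nodes at height $j^*$ that see only party 1.
\item For each $i<j^*$, parties 1 and 2 announce their contributions to $y_i=L(\X_{v^*},S_i)$, and then their contributions to $M_{y_i}\X_{v^*}$. Both maps are linear. By Property 1 of Lemma~\ref{lem:cb}, these messages determine the entire mask of $v^*$.
\end{enumerate}
Given the earlier messages, each message is a function of a single party. So the parties remain independent. The transcript has at most $3hd+4hD\leq\kappa/2-3b$ bits. By Fact~\ref{fact:fix}, at a further cost of $\eta$ in \eqref{eq:goal}, we may assume that
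\begin{equation}\label{eq:ent}
H_\infty(\X^i_v)\geq\kappa/2\quad\text{whenever $v\in\cV$ sees party $i$.}
\end{equation}
From now on, all probabilities refer to this conditioned source. There are a constant $\mu$ and a function $\Phi$ with $d$ output bits such that
\begin{equation}\label{eq:seed}
S_{j^*}=F\big(R(\X_{v^*0},\X_{v^*1})\oplus\mu\big)\oplus\Phi(\X^2,\X^3).
\end{equation}

\paragraph{Step 3: The seed $S_{j^*}$ is good for party 3}
Call a pair $(x,u)\in\zo^n\times\zo^d$ \emph{heavy} if for some $v\in\cW$,
\[
\Pr\big[L(\X^3_v,u)=L(x_v,u)\big]>2^{1-D}.
\]
Otherwise call it \emph{light}. If a distribution over $\zo^D$ is $\delta$-close to uniform, then its points of probability greater than $2^{1-D}$ have total mass at most $2\delta$. Since $L$ is strong and $\kappa/2\geq2D$, it follows from \eqref{eq:ent} that $(\X^3,\U_d)$ is heavy with probability at most $2h\eta$.

Now fix any value $x$ of $\X^3$, and then fix $\Phi(\X^2,x)$. The two inputs to $R$ in \eqref{eq:seed} remain independent. Except with probability $\eta$, both have min-entropy at least $\kappa/2-d-3b\geq q$. In that case Lemma~\ref{lem:cond} shows that $S_{j^*}$ takes each value with probability at most $4\cdot2^{-d}$. Averaging over $x$,
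\begin{equation}\label{eq:heavy}
\Pr[(\X^3,S_{j^*})\text{ is heavy}]\leq\eta+4\Pr[(\X^3,\U_d)\text{ is heavy}]\leq(8h+1)\eta.
\end{equation}
The fixings in this paragraph were used only to prove \eqref{eq:heavy}, and we now drop them.

\paragraph{Step 4: The higher seeds do not bias the output}
Fix any value $x^2$ of $\X^2$, and put $\A=\X^1$ and $\B=x^2\oplus\X^3$. Let $\sigma=(\sigma_1,\dots,\sigma_h)$ be any tuple of constant seeds. Write $S=(S_1,\dots,S_h)$ and $\xi=\bigoplus_{\tau\in J}G_\tau(\X;\sigma)$. We claim that
\begin{equation}\label{eq:key}
\Big|\E\Big[\one[S=\sigma]\cdot\one[(\X^3,\sigma_{j^*})\text{ is light}]\cdot(-1)^\xi\Big]\Big|\leq2^{2hd}\cdot2^{1-\lambda}.
\end{equation}

This claim finishes the proof. When $S=\sigma$, the bit $\xi$ equals the XOR in \eqref{eq:goal}. Summing \eqref{eq:key} over all $2^{hd}$ tuples and averaging over $x^2$, the outcomes in which $(\X^3,S_{j^*})$ is light contribute at most $2^{3hd+1-\lambda}\leq\eta$ to the bias. The heavy outcomes contribute at most $(8h+1)\eta$ by \eqref{eq:heavy}, and Steps 1 and 2 cost $4\eta$. This gives \eqref{eq:goal}.

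To prove \eqref{eq:key}, evaluate every mask and every node output with the constant seeds $\sigma$. By induction on $j$, we have $S=\sigma$ if and only if
\[
\bigoplus_{v\text{ at height }j}O_v(\X;\sigma_{<j})=\sigma_j\qquad\text{for all }j\in[h].
\]
The output of a node outside $\cW$ is a function of $\A$ alone or of $\B$ alone. So these nodes contribute $P_j(\A)\oplus P'_j(\B)$ to the $j$th equation, for some functions $P_j,P'_j$ with $d$ output bits. Partition the event that $(\X^3,\sigma_{j^*})$ is light according to the values of all $P_j(\A)$ and $P'_j(\B)$. This gives at most $2^{2hd}$ rectangles.

Let $\cR$ be one of them. On $\cR$, the event $S=\sigma$ is either impossible, or says exactly that $O_v$ takes a prescribed value for each $v\in\cW$. In the second case its indicator is $K(\rho\oplus\mu)$, where $\rho$ lists the entries of the tables $R(\X_{v0},\X_{v1})$ for $v\in\cW$, and $\mu$ now lists the entries of their masks. The circuit $K$ is an AND of at most $hd$ bits of $F$ or their negations. It has depth $5$ and size $n^{O(1)}\leq2^{\lambda-1}$.

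Thus \eqref{eq:key} follows from the masking lemma, once we check its hypotheses with $c=2q$. The first holds because each entry of $\rho$ has a parity decision tree of depth $q$, and a linear form of $\X=\A\oplus\B$ costs two bits of communication.

\paragraph{Step 5: The masks are pseudorandom}
It remains to check the second hypothesis. Let $g$ be a nonempty XOR of at most $t$ functions among $\xi$ and the entries of $\mu$. By definition, $g$ is an XOR of at most $(t+b)h\leq w$ calls of the form
\[
\CB\big(\A_v\oplus\B_v,\ L(\A_v,\sigma_i)\oplus L(\B_v,\sigma_i),\ (\tau,i)\big),\qquad v\in\cW,
\]
and their advice strings are distinct. Every node of $\cW$ is higher than $j^*$, so some call has $i=j^*$. Designate it as call $0$, and let $\hat v$ be its node.

Let $\cR'=\{\A\in\mathcal A,\B\in\mathcal B\}\subseteq\cR$ be a rectangle of positive probability. We show that $|\E[\one_{\cR'}(-1)^g]|\leq2^{1-w}$, which is at most $2^{-t(2q+2)}$. This is trivial if $\Pr[\B\in\mathcal B]<2^{1-w}$, so assume otherwise. The pair $(\X^3,\sigma_{j^*})$ is light throughout $\cR$, and therefore
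\[
H_\infty\big(L(\B_{\hat v},\sigma_{j^*})\mid\B\in\mathcal B\big)\geq(D-1)-(w-1)=D-w.
\]

Partition $\mathcal A$ according to the values $L(\A_v,\sigma_i)$ for all $v\in\cW$ and $i\in[h]$. There are at most $2^{h^2D}$ classes. Those of probability less than $2^{-w-h^2D}$ contribute at most $2^{-w}$ in total.

Condition on any other class and on $\B\in\mathcal B$. Then $\A$ and $\B$ are independent, and the second argument of every call is a function of $\B$. In call $0$ this argument has min-entropy at least $D-w$. By \eqref{eq:ent},
\[
H_\infty(\A_{\hat v})\geq\kappa/2-h^2D-w\geq D.
\]
So Lemma~\ref{lem:cb} bounds the conditional bias of $g$ by $2^{-w}$. Summing over the classes gives $|\E[\one_{\cR'}(-1)^g]|\leq2^{1-w}$. This proves \eqref{eq:key}, and with it Theorem~\ref{thm:core}. \qed

\subsection{Increasing the output length}\label{sec:long}

We now use the short output as a seed for the source itself. This method is due to Gabizon, Raz and Shaltiel \cite{GRS06} and Shaltiel \cite{Sha08}.

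\begin{proof}[Proof of Theorem~\ref{thm:seq}]
Let $L$ be the extractor of Theorem~\ref{thm:lext} with $m$ output bits, error $\eps/2$ and seed length $d=O(\log^3(n/\eps))$. Put $b=d+\lceil\log(n/\eps)\rceil+3$, and let $E$ be the first $d$ bits of the extractor in Theorem~\ref{thm:core}. Define $\Ext(x)=L(x,E(x))$. Choose $C$ so that $k\geq m+b+b^{C_3}$ and so that $k$ meets the entropy requirement of $L$.

Write $\X=\X^1\oplus\X^2\oplus\X^3$ as before, and let $u\in\zo^d$ be a constant. Fixing the three values $L(\X^i,u)$ preserves independence, and by linearity it fixes $L(\X,u)$. Except with probability $3\cdot2^{-b}$, each party keeps min-entropy at least $b^{C_3}$. Hence $L(\X,u)\circ E(\X)$ is $4\cdot2^{-b}$-close to $L(\X,u)\circ\U_d$. In particular,
\[
\frac12\sum_z\Big|\Pr[L(\X,u)=z,\ E(\X)=u]-2^{-d}\Pr[L(\X,u)=z]\Big|\leq4\cdot2^{-b}.
\]
Summing over $u$ shows that $\Ext(\X)$ is within distance $2^{d+2-b}\leq\eps/2$ of $L(\X,\U_d)$, which is $\eps/2$-close to uniform.
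\end{proof}

\section{A reduction from small-space sources to three independent sources}\label{sec:space}

To prove Theorem~\ref{thm:main}, we apply a reduction of Chattopadhyay and Liao \cite{CL22} twice. We repeat their argument in order to record that the second part is again a small-space source.

\begin{lemma}[\cite{CL22}]\label{lem:split}
Let $k_1,k_2>0$ and $\delta\in(0,1)$. Let $\X$ be a space $s$ source over at most $n$ bits with min-entropy
\[
k\geq k_1+k_2+2s+2\log(n/\delta)+1.
\]
Then $\X$ is $2\delta$-close to a convex combination of sources $\X_1\circ\X_2$, where $\X_1,\X_2$ are independent, $H_\infty(\X_i)\geq k_i$, and $\X_2$ is a space $s$ source.
\end{lemma}

\begin{proof}
For a vertex $v$ of the graph generating $\X$, let $H(v)$ be the min-entropy of the output of a walk started at $v$. Put $\theta=k_2+s+1+\log(n/\delta)$, and let $\mathbf V$ be the first vertex on the walk with $H(\mathbf V)<\theta$. It exists because $H=0$ in the last layer, and it is not the start vertex. The event $\mathbf V=v$ depends only on the walk up to $v$. Conditioned on this event, the outputs $\X_1$ before $v$ and $\X_2$ after $v$ are independent, and $\X_2$ is a space $s$ source with min-entropy $H(v)$.

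After merging parallel edges with the same bit, each vertex has at most $2^{s+1}$ outgoing edges. So except with probability $\delta$, every edge of the walk has transition probability at least $\delta/(n2^{s+1})$. An edge from $u$ to $v$ with probability $p$ satisfies $H(v)\geq H(u)-\log(1/p)$. The predecessor of $\mathbf V$ has $H\geq\theta$, so $H(\mathbf V)\geq k_2$ except with probability $\delta$.

The variable $\mathbf V$ takes at most $n2^s$ values. By Fact~\ref{fact:fix}, except with probability $\delta$ over its value $v$,
\[
H_\infty(\X_1)+H(v)=H_\infty(\X\mid\mathbf V=v)\geq k-s-\log(n/\delta).
\]
Since $H(v)<\theta$, this gives $H_\infty(\X_1)\geq k_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k'=m+\polylog(n/\eps)$ be the entropy required by Theorem~\ref{thm:seq} for $m$ output bits and error $\eps/2$. Put $\delta=\eps/8$. If $C$ is large enough, then
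\[
k\geq3k'+4s+4\log(n/\delta)+2.
\]
Apply Lemma~\ref{lem:split} with $k_1=k'$ and $k_2=2k'+2s+2\log(n/\delta)+1$. Then apply it to the second part with $k_1=k_2=k'$. The source is thus $4\delta$-close to a convex combination of $(n,3,k')$-independent source sequences. The extractor of Theorem~\ref{thm:seq} therefore has error at most $4\delta+\eps/2=\eps$ on it.
\end{proof}

\section{Future directions}\label{sec:future}

We have shown that explicit small-space extractors need only $O(s)+\polylog(n/\eps)$ entropy, for every error $\eps$. Three questions remain.

\begin{problem}
\emph{Optimal dependence on space:} Replace $4s$ with $2s$ in Theorem~\ref{thm:main}.
\end{problem}

\begin{problem}
\emph{Optimal dependence on error:} Replace $\log^C(n/\eps)$ with $O(\log(n/\eps))$ in Theorem~\ref{thm:main}.
\end{problem}

\begin{problem}
\emph{Sources without interval structure:} Construct low-error extractors for affine or sumset sources with polylogarithmic entropy.
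\end{problem}

By Lemma~\ref{lem:split}, the first would follow from a two-party version of Theorem~\ref{thm:seq}. The second seems to require avoiding Braverman's theorem, since each of our two uses of it loses a polynomial. For the third, our analysis sums over the values of all candidate seeds, so it needs their number to be much smaller than the entropy. The interval structure is what allowed us to use only $\log n$ of them.

\begin{thebibliography}{KRVZ11}
\small

\bibitem[AGM03]{AGM03} N. Alon, O. Goldreich and Y. Mansour. Almost $k$-wise independence versus $k$-wise independence. \emph{Inform. Process. Lett.}, 2003.

\bibitem[BCDT19]{BCDT19} A. Ben-Aroya, G. Cohen, D. Doron and A. Ta-Shma. Two-source condensers with low error and small entropy gap via entropy-resilient functions. RANDOM 2019.

\bibitem[BDT17]{BDT17} A. Ben-Aroya, D. Doron and A. Ta-Shma. An efficient reduction from two-source to non-malleable extractors: achieving near-logarithmic min-entropy. STOC 2017.

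\bibitem[Bra10]{Bra10} M. Braverman. Polylogarithmic independence fools $\mathsf{AC}^0$ circuits. \emph{J. ACM}, 2010.

\bibitem[BRSW12]{BRSW12} B. Barak, A. Rao, R. Shaltiel and A. Wigderson. 2-source dispersers for $n^{o(1)}$ entropy, and Ramsey graphs beating the Frankl--Wilson construction. \emph{Ann. of Math.}, 2012.

\bibitem[CG21]{CG21} E. Chattopadhyay and J. Goodman. Improved extractors for small-space sources. FOCS 2021. arXiv:2007.07772.

\bibitem[CG25]{CG25} E. Chattopadhyay and J. Goodman. Leakage-resilient extractors against number-on-forehead protocols. STOC 2025. arXiv:2506.12595.

\bibitem[CGL16]{CGL16} E. Chattopadhyay, V. Goyal and X. Li. Non-malleable extractors and codes, with their many tampered extensions. STOC 2016.

\bibitem[CI17]{CI17} M. Cheraghchi and P. Indyk. Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform. \emph{ACM Trans. Algorithms}, 2017. arXiv:1504.07648.

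\bibitem[CL16]{CL16} E. Chattopadhyay and X. Li. Extractors for sumset sources. STOC 2016.

\bibitem[CL22]{CL22} E. Chattopadhyay and J.-J. Liao. Extractors for sum of two sources. STOC 2022. arXiv:2110.12652.

\bibitem[CZ19]{CZ19} E. Chattopadhyay and D. Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.}, 2019.

\bibitem[GPW17]{GPW17} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. FOCS 2017.

\bibitem[GRS06]{GRS06} A. Gabizon, R. Raz and R. Shaltiel. Deterministic extractors for bit-fixing sources by obtaining an independent seed. \emph{SIAM J. Comput.}, 2006.

\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 2009.

\bibitem[KRVZ11]{KRVZ11} J. Kamp, A. Rao, S. Vadhan and D. Zuckerman. Deterministic extractors for small-space sources. \emph{J. Comput. System Sci.}, 2011.

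\bibitem[Li15]{Li15} X. Li. Three-source extractors for polylogarithmic min-entropy. FOCS 2015.

\bibitem[Li16]{Li16} X. Li. Improved two-source extractors, and affine extractors for polylogarithmic entropy. FOCS 2016.

\bibitem[Li23]{Li23} X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. FOCS 2023. arXiv:2303.06802.

\bibitem[Li26]{Li26} X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086, 2026.

\bibitem[RRV02]{RRV02} R. Raz, O. Reingold and S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. System Sci.}, 2002.

\bibitem[Sha08]{Sha08} R. Shaltiel. How to get more mileage from randomness extractors. \emph{Random Structures Algorithms}, 2008.

\bibitem[Tre01]{Tre01} L. Trevisan. Extractors and pseudorandom generators. \emph{J. ACM}, 2001.

\bibitem[TV00]{TV00} L. Trevisan and S. Vadhan. Extracting randomness from samplable distributions. FOCS 2000.

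\end{thebibliography}
\end{document}
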